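\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\ad}{ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{classical}{Reshetnyak--Manfredi--Villamor theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Finite distortion on sub-Riemannian manifolds]{Openness and discreteness for mappings of finite distortion on sub-Riemannian manifolds}
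\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a non-constant continuous $W^{1,Q}_{\loc}$-map of finite distortion $K\in L^p_\loc$ between oriented equiregular sub-Riemannian $n$-manifolds of Hausdorff dimension $Q$. We prove that $f$ is open and discrete if $p>Q-1$. When the tangent groups have no Euclidean factor, $p>(Q-1)/2$ is enough. On contact manifolds and $H$-type groups, $p>2-2/Q$ is enough, so that square integrability of the distortion suffices in every dimension. The exponent previously known on $H$-type groups was $p>Q-1$. We also prove a single-value version of the first statement, in which the Jacobian may change sign.
\end{abstract}

\maketitle

\section{Introduction}

A map $f\in W^{1,n}_\loc(\Omega,\R^n)$ on a domain $\Omega\subset\R^n$ has \emph{finite distortion} if
\begin{equation}\label{eq:euclid}
 \abs{Df(x)}^n\le K(x)J_f(x)
\end{equation}
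almost everywhere (a.e.) for a measurable $K\colon\Omega\to[1,\infty)$. It is \emph{quasiregular} if $K$ is bounded. Such a map has a continuous representative, and the integrability of $K$ controls its topology. The basic result is due to Reshetnyak \cite{Re} for bounded $K$, and to Manfredi and Villamor \cite{MV} in general.

\begin{classical}
A non-constant solution of \eqref{eq:euclid} with $K\in L^p_\loc$, $p>n-1$, is open, discrete and sense-preserving.
\end{classical}

Discreteness means that every fiber consists of isolated points. The local index $i(x,f)$ is then defined, and $f$ is sense-preserving if it is always positive. In the plane, Iwaniec and \v Sver\'ak \cite{IS} showed that $p=1$ suffices. For $n\ge3$ the theorem fails at $p=n-1$, by an example of Hencl and Rajala \cite{HR}.

Heinonen and Holopainen \cite{HH} began the corresponding theory on Carnot groups, where the Hausdorff dimension $Q$ takes the place of $n$. They proved Reshetnyak's theorem on groups of $H$-type; see \cite{Da,Vo1} for the natural Sobolev assumptions. Basalaev and Vodopyanov \cite{BV} extended it to $K\in L^p_\loc$ with $p>Q-1$, on $H$-type groups and on other groups that carry a $Q$-harmonic logarithm of a $C^2$ homogeneous norm. These proofs need a sufficiently regular singular solution of the $Q$-Laplace equation. Other parts of Reshetnyak's theory were carried over to all Carnot groups by Kleiner, M\"uller and Xie \cite{KMX2}. On sub-Riemannian manifolds, the theory developed in \cite{FLP,GNWX} includes openness and discreteness in the definition of quasiregularity. This leaves the problem of deriving them from a distortion inequality.

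We solve this problem on all equiregular manifolds. We also show that, contrary to what the Euclidean case suggests, $Q-1$ is far from the critical exponent even on the Heisenberg groups.

Throughout, $M$ and $N$ are smooth, connected, oriented, equiregular sub-Riemannian manifolds with the same dimension $n\ge2$ and the same Hausdorff dimension $Q$. They carry smooth positive volume forms $\mu$ and $\nu$. On both, $H$ is the horizontal bundle, $d$ the Carnot--Carath\'eodory distance, $\nabla$ the horizontal gradient, and $\g_x$ the graded nilpotent tangent algebra at $x$. All Sobolev spaces are horizontal.

\begin{defn}\label{def:sobolev}
A continuous map $f\colon M\to N$ is in $W^{1,Q}_\loc(M,N)$ if there are linear maps $Df(x)\colon H_x\to H_{f(x)}$, measurable in $x$ and with $\abs{Df}\in L^Q_\loc$, such that $X(\varphi\circ f)=d\varphi(Df\,X)$ weakly for all smooth functions $\varphi$ and smooth horizontal fields $X$.
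\end{defn}

For a.e.\ $x$, the map $Df(x)$ extends uniquely to a graded homomorphism $\g_x\to\g_{f(x)}$, the approximate Pansu differential; see Lemma~\ref{lem:diff}. Its determinant with respect to $\mu$ and $\nu$ is the \emph{Jacobian} $J_f(x)$. Continuity is a standing assumption here. For mappings of finite distortion of a Carnot group it is automatic \cite{Vo2}.

Recall that $H$ is \emph{fat} if it has step two and the form $\xi([\cdot,\cdot])$ on $H_x$ is non-degenerate for every non-zero linear functional $\xi$ on the second layer of $\g_x$. Contact manifolds and $H$-type groups are fat. Our main result is the following.

\begin{thm}\label{thm:main}
Let $f\in W^{1,Q}_\loc(M,N)$ be continuous and non-constant, and suppose that
\begin{equation}\label{eq:fd}
 \abs{Df}^Q\le KJ_f\quad\text{a.e.},\qquad 1\le K\in L^p_\loc(M).
\end{equation}
Then $f$ is open, discrete and sense-preserving in each of the following cases:
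\begin{enumerate}[label=\textup{(\roman*)}]
\item $p>Q-1$;
\item $p>(Q-1)/2$, and no $\g_x$ with $x\in M$ contains a non-zero horizontal central vector;
\item $p>2-2/Q$, and $M$ and $N$ are fat.
\end{enumerate}
\end{thm}

The algebraic condition in (ii) says that no tangent group of $M$ has a Euclidean factor. Case (iii) gives a condition that does not depend on the dimension.

\begin{cor}
On contact manifolds and on domains of $H$-type groups, every non-constant continuous $W^{1,Q}_\loc$-solution of \eqref{eq:fd} with $K\in L^2_\loc$ is open and discrete.
\end{cor}

For the $m$th Heisenberg group, Theorem~\ref{thm:main} replaces the condition $p>2m+1$ of \cite{BV} by $p>(2m+1)/(m+1)$. The exponent in (i) cannot be lowered in that generality, by \cite{HR}. We do not know whether the exponents in (ii) and (iii) are optimal. Some integrability is needed: for the contact form $dz-y\,dx$, the map $(x,y,z)\mapsto(x,2yz,z^2)$ has $J_f=4z^2$ and distortion in $L^p_\loc$ for all $p<1/2$, but it is neither open nor discrete.

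Case (i) follows from a statement about a single fiber, which allows $J_f$ to change sign.

\begin{thm}\label{thm:value}
Let $f\in W^{1,Q}_\loc(M,N)$ be continuous, let $y_0\in N$, and suppose that
\begin{equation}\label{eq:value}
 \abs{Df}^Q\le KJ_f+\Sigma\, d(f,y_0)^Q\quad\text{a.e.},
\end{equation}
where $1\le K\in L^p_\loc$, $0\le\Sigma/K\in L^q_\loc$, $p>Q-1$ and $1/p+1/q<1$. If $f\not\equiv y_0$, then $f^{-1}\{y_0\}$ is discrete and the local index is positive at each of its points. In particular, $f$ maps neighborhoods of these points onto neighborhoods of $y_0$.
\end{thm}

In $\R^n$, this is due to Kangasniemi and Onninen \cite{KO} for constant $K$, and to Kangasniemi, Onninen and Zhu \cite{KOZ} in general. Zhong \cite{Zh} treated constant $K$ on $H$-type groups.

\subsection{The Piola identity}
Let $Df^\#(x)\colon H_{f(x)}\to H_x$ be the horizontal block of the adjugate of the Pansu differential. Thus $Df^\#=J_f\,Df^{-1}$ where $J_f\ne0$. Both theorems rest on the following formula, which needs no distortion assumption.

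\begin{thm}\label{thm:piola}
Let $f\in W^{1,Q}_\loc(M,N)$ be continuous. For every smooth horizontal field $V$ on $N$ and every compactly supported Lipschitz function $\eta$ on $M$,
\[
 \int_M\eta\,(\dv_\nu V)(f)\,J_f\,d\mu=-\int_M\langle\nabla\eta,Df^\#V(f)\rangle\,d\mu .
\]
\end{thm}

Kleiner, M\"uller and Xie proved pullback theorems of this kind on equiregular manifolds for Sobolev exponents above $Q$ \cite[Appendix A]{KMX1}, and on Carnot groups for lower exponents \cite{KMX2}. We use their idea of mollifying with a center of mass. To reach the exponent $Q$ on manifolds, we average only over points where a maximal function of $\abs{Df}$ is not too large.

\subsection{Structure of this paper}
Section~\ref{sec:blowup} sets up the blow-up procedure, and Section~\ref{sec:approx} proves Theorem~\ref{thm:piola}. In Section~\ref{sec:cacc} we combine it with the Poincar\'e inequality of the target. This gives logarithmic estimates like those of Onninen and Zhong \cite{OZ}, with no use of $Q$-harmonic functions.

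Section~\ref{sec:degree} proves Theorem~\ref{thm:value}. The positivity of the degree comes from the mechanism of \cite{KO,KOZ}: a degree that is not positive forces $\log d(f,y_0)$ to be bounded.

Section~\ref{sec:low} proves cases (ii) and (iii) of Theorem~\ref{thm:main}. There the Lie bracket gives an improved bound for $Df^\#$, that is, for the inner distortion. Rajala \cite{Ra} used separate assumptions on the inner distortion in $\R^n$. We exploit the bound with a metric version of the cutoff argument of Bella and Sch\"affner \cite{BS1,BS2}, and then count the points of a fiber directly.

\section{Blow-ups}\label{sec:blowup}

All our arguments are local, and constants may depend on the small neighborhoods in which we work. Integrals over $M$ and $N$ are taken with respect to $\mu$ and $\nu$.

Choose a local frame $X_1,\dots,X_n$ adapted to the flag of $H$, with weights $w_j$ and with $\mu(X_1,\dots,X_n)=1$. Then $\sum w_j=Q$, and $[X_i,X_j]=\sum_kc_{ij}^kX_k$ with $c^k_{ij}=0$ for $w_k>w_i+w_j$. The numbers $c_{ij}^k(x)$ with $w_k=w_i+w_j$ are the structure constants of $\g_x$. We identify $\g_x$ and its group with $\R^n$, and write $\delta_ru=(r^{w_j}u_j)_j$. On $N$ we choose a frame $Y_i$ with weights $w_i'$ in the same way. The following notation is used on both manifolds:
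\[
 \Phi_{x,r}(u)=\exp\Big(\sum_j r^{w_j}u_jX_j\Big)(x),\qquad \Theta(x,z)=\Phi_{x,1}^{-1}(z).
\]

We use three standard local facts.
\begin{enumerate}[label=(F\arabic*)]
\item We have $d(x,z)\approx\norm{\Theta(x,z)}$, where $\norm u=\max_j\abs{u_j}^{1/w_j}$, and $\mu(B(x,r))\approx r^Q$. Nearby points are joined by geodesics \cite{NSW,Be}.
\item The Poincar\'e inequality $\int_B\abs{u-u_B}\le Cr\int_{2B}\abs{\nabla u}$ holds on balls of radius $r$, and so does its $L^s$ version \cite{Je,HK}. If $u$ has compact support in a small ball, then $\norm u_{sQ/(Q-s)}\le C\norm{\nabla u}_s$ for $1\le s<Q$, and $\abs u\le CI\abs{\nabla u}$ a.e. Here $Ig(x)=\int d(x,z)^{1-Q}g(z)\,dz$.
\item (Friedrichs' lemma; see \cite{GN,HK}.) Let $X$ be a smooth field and $\phi_\eps$ a standard mollifier in a chart. The commutator $X(u*\phi_\eps)-(Xu)*\phi_\eps$ is bounded in $L^1$ if $u$ is a compactly supported measure. It tends to zero in $L^s_\loc$ if $u\in L^s_\loc$, $1\le s<\infty$, and locally uniformly if $u$ is continuous. Moreover, $\abs{\nabla u}\le1$ for $1$-Lipschitz $u$.
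\end{enumerate}

We first recall the nilpotent approximation in the form we need.

\begin{lemma}\label{lem:scaling}
For $u,v$ in a bounded set and small $r>0$, let
\[
 X_j^{x,r}=\Phi_{x,r}^*(r^{w_j}X_j),\qquad
 \Theta^{x,r}(u,v)=\delta_{1/r}\Theta(\Phi_{x,r}(u),\Phi_{x,r}(v)).
\]
These objects, and $r^{-Q}\Phi_{x,r}^*\mu$, extend to $r=0$ smoothly in all variables. At $r=0$ they are, respectively, the left-invariant field with value $e_j$ at the origin, the product $u^{-1}\cdot v$, and Lebesgue measure.
\end{lemma}

\begin{proof}
Let the $j$th column of $W(t)$ consist of the components of $\partial_{u_j}[\Phi_{x,r}(tu)]$ in the frame $r^{w_k}X_k$. Commuting $\partial_t$ and $\partial_{u_j}$ gives
\[
 W'=\mathrm{Id}-\Gamma W,\qquad W(0)=0,\qquad
 \Gamma_{kj}=\sum_iu_i\,r^{w_i+w_j-w_k}c_{ij}^k(\Phi_{x,r}(tu)).
\]
Only non-negative powers of $r$ occur, so $W$ is smooth up to $r=0$. At $r=0$ we get $W(1)=(1-e^{-\ad u})/\ad u$. This is the Maurer--Cartan form in exponential coordinates, and it has determinant one. The columns of $W(1)^{-1}$ are the $X_j^{x,r}(u)$, and $\det W(1)$ is the density of $r^{-Q}\Phi^*_{x,r}\mu$. Finally, $\Theta^{x,r}(u,v)$ is the solution $\xi$ of $\exp(\sum\xi_jX_j^{x,r})(u)=v$. At $r=0$ this equation reads $u\cdot\xi=v$, so the implicit function theorem applies.
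\end{proof}

Let $f$ be as in Definition~\ref{def:sobolev}. Mollifying $d(\cdot,y)$ and using (F3), we get $\abs{\nabla d(f,y)}\le\abs{Df}$ for every $y$. Let $\cM$ be the maximal operator on a small neighborhood. By (F2) and the usual telescoping argument \cite{HK}, the function $h=1+C\cM\abs{Df}\in L^Q$ satisfies
\begin{equation}\label{eq:haj}
 d(f(x),f(z))\le d(x,z)\,(h(x)+h(z))
\end{equation}
on a smaller neighborhood. Put $E_\lambda=\{h\le\lambda\}$. The next lemma is a version of the differentiability theorems of \cite{Pa,MM,GNWX}.

\begin{lemma}\label{lem:diff}
Let $x\in E_\lambda$ be a density point of $E_\lambda$ and a Lebesgue point of the matrix of $Df$. Then $Df(x)$ extends to a graded homomorphism $A=A(x)\colon\g_x\to\g_{f(x)}$. The maps $f^r=\Phi_{f(x),r}^{-1}\circ f\circ\Phi_{x,r}$ satisfy, for every $R$,
\begin{equation}\label{eq:diff}
 \sup\{\abs{f^r(u)-Au}:\abs u\le R,\ \Phi_{x,r}(u)\in E_\lambda\}\to0\quad\text{as }r\to0 .
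\end{equation}
\end{lemma}

\begin{proof}
Let $y=f(x)$ and let $D$ be the matrix of $Df$. The sets $\Phi_{x,r}^{-1}E_\lambda$ fill out every bounded set in measure. On them, \eqref{eq:haj} and (F1) show that the $f^r$ are locally bounded and that
\[
 \norm{\Theta^{y,r}(f^r(u),f^r(v))}\le C\lambda\norm{\Theta^{x,r}(u,v)}.
\]
By the Arzel\`a--Ascoli argument, every sequence $r\to0$ has a subsequence along which $f^r$ converges in the sense of \eqref{eq:diff} to a continuous map $F$ with $F(0)=0$. For $\varphi\in C_0^\infty(\R^n)$ and $w_j=1$, we have
\[
 X_j^{x,r}(\varphi\circ f^r)=\sum_{w_i'=1}(D_{ij}\circ\Phi_{x,r})\,(Y_i^{y,r}\varphi)\circ f^r .
\]
This passes to the limit in distributions, with $D_{ij}(x)$ on the right. Since $F$ is continuous, the limit equation holds along every flow line of $X_j^{x,0}$. Hence $F(u\cdot te_j)=F(u)\cdot tD(x)e_j$. The elements $te_j$ with $w_j=1$ generate the group, so $F$ is a homomorphism that commutes with dilations. It is determined by $D(x)$, and therefore the whole family converges.
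\end{proof}

Every layer is spanned by brackets of horizontal vectors, so $\abs{A_{ij}}\le C\abs{Df}^{w_i'}$. In particular,
\begin{equation}\label{eq:hadamard}
 \abs{J_f}\le C\abs{Df}^Q,\qquad\abs{Df^\#}\le C\abs{Df}^{Q-1}.
\end{equation}

\begin{cor}\label{cor:area}
There is a $\sigma$-compact set $G$ of full measure such that $\nu(f(S\cap G))\le\int_S\abs{J_f}$ for every open set $S$.
\end{cor}

\begin{proof}
Let $x$ be as in Lemma~\ref{lem:diff} and also a Lebesgue point of $J_f$. The sets $T=\Phi_{x,r}\{\abs u\le1\}$ are comparable to balls, and \eqref{eq:diff} gives $\nu(f(T\cap E_\lambda))\le\int_T\abs{J_f}+o(\mu(T))$. The restriction of $f$ to $E_\lambda$ is Lipschitz, so it preserves null sets. Vitali's covering theorem now gives $\nu(f(S\cap E_\lambda))\le\int_S\abs{J_f}$. Let $\lambda\to\infty$ and choose $G\subset\{h<\infty\}$.
\end{proof}

\section{Smooth approximation}\label{sec:approx}

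\begin{lemma}\label{lem:approx}
Every point of $M$ has a neighborhood $\Omega$ on which $f$ is a uniform limit of smooth maps $f_t$, $t\to0$, with the following property. If $Df_t\,X_j=\sum_ia^t_{ij}Y_i$, then in $L^1(\Omega)$
\[
 \det a^t\to J_f,\qquad
 \cof_{ij}a^t\to\begin{cases}(Df^\#)_{ji},&w_i'=1,\ w_j=1,\\0,&w_i'=1,\ w_j>1.\end{cases}
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the center of mass.}
Let $y_0$ be the image of the given point. Since $\Theta^{y,r}(0,v)=v$ and $\Theta^{y,r}(c,c)=0$, Lemma~\ref{lem:scaling} gives $\theta,r_0>0$ such that
\begin{equation}\label{eq:contraction}
 \abs{\mathrm{Id}+\partial_c\Theta^{y,r}(c,v)}\le\tfrac12
 \quad\text{for }\abs c,\abs v\le\theta,\ 0\le r\le r_0,\ y\text{ near }y_0 .
\end{equation}
Let $m$ be a probability measure on $\{\abs v\le\theta/4\}$. Then $c\mapsto c+\int\Theta^{y,r}(c,v)\,dm(v)$ is a contraction of $\{\abs c\le\theta\}$. Hence $\int\Theta^{y,r}(c,v)\,dm(v)=0$ has exactly one solution in this ball, and it satisfies $\abs c\le\theta/2$.

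Taking $(y,r)=(y_0,r_0)$, we see that each probability measure $m$ concentrated near $y_0$ has a unique \emph{center} $c\in\Phi_{y_0,r_0}\{\abs v\le\theta\}$ with $\int\Theta(c,\cdot)\,dm=0$. Since $\delta_r$ is linear, this equation keeps its form in every chart $\Phi_{y,r}$. By uniqueness, the solution found in such a chart is the center whenever $r$ is small and $y$ is near $y_0$.

\emph{Step 2: the maps $f_t$.}
For a constant $\Lambda\ge2$, let
\[
 S_t=\{z:h(z)\le\Lambda\,h_{B(z,2t)}\}.
\]
If $z\in B(x,t)$, then $B(x,t)\subset B(z,2t)\subset B(x,3t)$. This and Chebyshev's inequality give
\begin{equation}\label{eq:good}
 \mu(B(x,t)\setminus S_t)\le Ct^Q/\Lambda,\qquad
 h\le C\Lambda\,h_{B(x,3t)}\ \text{ on }S_t\cap B(x,t).
\end{equation}
Choose an even $\phi\in C_0^\infty(\R^n)$ with $\phi\ge0$ and $\int\phi=1$, and put $k_t(x,z)=t^{-Q}\phi(\delta_{1/t}\Theta(x,z))$. We take the support of $\phi$ so small that $k_t(x,\cdot)$ is supported in $B(x,t/2)$. Fix $\Lambda$ so that $\int_{S_t}k_t(x,z)\,dz\ge1/2$ for all small $t$. Define $f_t(x)$ to be the center determined by
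\[
 \int_{S_t}k_t(x,z)\,\Theta(f_t(x),f(z))\,dz=0 .
\]
By \eqref{eq:contraction} and the implicit function theorem, $f_t$ is smooth.

\emph{Step 3: domination.}
Fix $x$, and suppose that $y$ and a small $r$ satisfy
\begin{equation}\label{eq:chart}
 f(S_t\cap B(x,t))\subset\Phi_{y,r}\{\abs v\le\theta/4\}.
\end{equation}
Write $\tilde f=\Phi_{y,r}^{-1}\circ f\circ\Phi_{x,t}$ and $F=\Phi_{y,r}^{-1}\circ f_t\circ\Phi_{x,t}$, and let $\mu_t=t^{-Q}\Phi_{x,t}^*\mu$. For $u$ near $0$, Step 1 shows that $\abs{F(u)}\le\theta/2$ and $\Psi_t(u,F(u))=0$, where
\[
 \Psi_t(u,c)=\int_{\Phi_{x,t}^{-1}S_t}\phi(\Theta^{x,t}(u,v))\,\Theta^{y,r}(c,\tilde f(v))\,d\mu_t(v).
\]
By Lemma~\ref{lem:scaling} and \eqref{eq:contraction}, both $\partial_u\Psi_t$ and $(\partial_c\Psi_t)^{-1}$ are uniformly bounded. Thus $\abs{DF(0)}\le C$. On the other hand,
\begin{equation}\label{eq:DF}
 DF(0)e_j=\sum_it^{w_j}r^{-w_i'}a^t_{ij}(x)\,Y_i^{y,r}(F(0)).
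\end{equation}

By \eqref{eq:haj} and \eqref{eq:good}, condition \eqref{eq:chart} holds for any $y\in f(S_t\cap B(x,t))$ and $r=Ct\,h_{B(x,3t)}$. Here $r\le C\norm h_{L^Q(B(x,3t))}$ tends to zero uniformly in $x$. It follows that $f_t\to f$ uniformly. By \eqref{eq:DF}, the matrix $b^t_{ij}=t^{w_j-w_i'}a_{ij}^t$ satisfies
\begin{equation}\label{eq:dom}
 \abs{b^t_{ij}}\le C(\cM h)^{w_i'}.
\end{equation}

\emph{Step 4: convergence.}
Let $x$ be as in Lemma~\ref{lem:diff} and also a Lebesgue point of $h$. Since $h(x)>0$ and $\Lambda\ge2$, we have $\mu(B(x,t)\setminus S_t)=o(t^Q)$. This time we use \eqref{eq:chart} with $y=f(x)$ and $r=\kappa t$, where $\kappa=C\cM h(x)$. Then $\tilde f\to\tilde A=\delta_{1/\kappa}A(x)$ locally in measure. By bounded convergence, $\Psi_t$ and its first derivatives converge at $u=0$, uniformly for $\abs c\le\theta$, to those of
\[
 \Psi_0(u,c)=\int\phi(u^{-1}\cdot v)\,(c^{-1}\cdot\tilde Av)\,dv .
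\]
As $\tilde A$ is a homomorphism and $\phi$ is even, $\Psi_0(u,\tilde Au)=\int\phi(v)\tilde Av\,dv=0$. The uniqueness in Step 1 gives $F(0)\to0$, and implicit differentiation gives $DF(0)\to\tilde A$. By \eqref{eq:DF}, $b^t(x)\to A(x)$.

Finally, $\sum w_j=\sum w_i'$ implies that
\[
 \det a^t=\det b^t,\qquad\cof_{ij}a^t=t^{w_j-w_i'}\cof_{ij}b^t.
\]
By \eqref{eq:dom}, $\det b^t$ and $\cof_{ij}b^t$ are dominated by $C(\cM h)^Q\in L^1$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:piola}]
By a partition of unity and (F3), we may assume that $\eta\in C_0^\infty(\Omega)$. Write $V=\sum_{w_i'=1}V_iY_i$. Stokes' theorem for $\eta f_t^*(\iota_V\nu)$ gives
\[
 \int\eta\,(\dv_\nu V)(f_t)\det a^t=-\sum_{i,j}\int V_i(f_t)\,(\cof_{ij}a^t)\,X_j\eta .
\]
Now let $t\to0$.
\end{proof}

\begin{cor}\label{cor:degree}
Let $U\Subset\Omega$ be open, and let $B(y_0,r)$ be disjoint from $f(\partial U)$. Then $f_*(1_UJ_f\mu)=\deg(f,y_0,U)\,\nu$ as measures on $B(y_0,r)$.
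\end{cor}

\begin{proof}
Let $\psi$ be continuous with compact support in $B(y_0,r)$. For small $t$, the smooth degree formula and the stability of the degree give $\int_U\psi(f_t)\det a^t=\deg(f,y_0,U)\int\psi$. Let $t\to0$.
\end{proof}

\section{Caccioppoli inequalities}\label{sec:cacc}

Fix $y_0\in N$ and a small $R_0<e^{-2}$. From now on, $\Omega$ is a small neighborhood of a point of $f^{-1}\{y_0\}$, with $f(\Omega)\subset B(y_0,R_0)$. For $0<\eps<R_0$ we write
\[
 \rho=d(f,y_0),\quad\ell=\log(1/\rho),\quad\rho_\eps=\max(\rho,\eps),\quad\ell_\eps=\log(1/\rho_\eps).
\]
A \emph{cutoff} is a non-negative Lipschitz function with compact support in $\Omega$.

\begin{lemma}\label{lem:push}
Let $\eta$ be a cutoff, and let $\tau=f_*(\abs{\nabla\eta}\abs{Df^\#}\mu)$. Then $f_*(\eta J_f\mu)=P\nu$ with $P\in L^1$. Suppose that $B=B(y_0,r)$, $r\le2R_0$, and that $P$ vanishes on a subset of $B$ of measure at least $\kappa\nu(B)$. Then, with $C=C(\kappa)$,
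\begin{gather}
 \abs{P(y)}\le C\int d(y,z)^{1-Q}\,d\tau(z)\quad\text{for a.e. }y\in B,\label{eq:P1}\\
 \int_B\abs P\le C\int(r-d(z,y_0))_+\,d\tau(z).\label{eq:P2}
\end{gather}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:piola}, the horizontal derivatives of $f_*(\eta J_f\mu)$ are measures bounded by $C\tau$. By (F3), its mollifications are bounded in $W^{1,1}$, and hence in $L^{Q/(Q-1)}$. This gives the density $P$. Applying (F2) to the mollifications and using (F3) again, we get
\begin{equation}\label{eq:BV}
 \int_{B(z,t)}\abs{P-P_{B(z,t)}}\le Ct\,\tau(\overline B(z,2t)).
\end{equation}

Let $y\in B$ be a Lebesgue point of $P$, and put $t_k=(9/10)^kr$. On a geodesic from $y$ to $y_0$, let $z_k$ be the point at distance $\min(t_k,d(y,y_0))$ from $y$. Let $B_k=B(z_k,t_k/4)$. Then $B_0=B(y_0,r/4)$, and $B_k\cap B_{k+1}$ contains a ball of radius $t_k/10$. On the closure of $2B_k$ we have $d(y,z)\le3t_k/2$ and $r-d(z,y_0)\ge t_k/2$. Summing \eqref{eq:BV} along this chain gives
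\[
 \abs{P(y)-P_{B_0}}\le C\int_{\{z\in B\,:\,d(y,z)\le3(r-d(z,y_0))\}}d(y,z)^{1-Q}\,d\tau(z).
\]
By Fubini's theorem, the integral of the right side over $y\in B$ is at most $C\int(r-d(z,y_0))_+\,d\tau$. Integrating over the set where $P=0$, we also find that
\[
 \abs{P_{B_0}}\le Cr^{-Q}\int(r-d(z,y_0))_+\,d\tau\le Cr^{1-Q}\tau(B).
\]
Both estimates follow.
\end{proof}

The hypothesis of the lemma always holds for $r=2R_0$, since $P=0$ outside $B(y_0,R_0)$. Thus, for every cutoff $\zeta$ and every bounded Borel function $\psi\ge0$ on $B(y_0,R_0)$, \eqref{eq:P1} with $\eta=\zeta^Q$ gives
\begin{equation}\label{eq:riesz}
 \int\zeta^Q\psi(f)J_f\le C\int\zeta^{Q-1}\abs{\nabla\zeta}\abs{Df^\#}\,(I\psi)(f).
\end{equation}

Now suppose that \eqref{eq:value} holds, and put $\cJ=J_f+\rho^Q\Sigma/K$. Then $\abs{Df}^Q\le K\cJ$. We work under the assumptions
\begin{equation}\label{eq:L}
 \abs{Df^\#}^Q\le CL\cJ^{Q-1},\qquad L,\ \Sigma/K\in L^1_\loc,\qquad K\in L^p_\loc,\quad 1<p<\infty.
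\end{equation}
By \eqref{eq:hadamard}, the first inequality always holds with $L=K^{Q-1}$. We set
\[
 s=\frac{Qp}{p+1}\in(1,Q),
\]
so that H\"older's inequality gives $\norm g_s\le C\norm{K^{-1/Q}g}_Q$ on $\Omega$.

\begin{lemma}\label{lem:cacc}
Assume \eqref{eq:L}, and let $0\le\beta\le\beta_0<Q-1$. For every cutoff $\zeta$,
\[
 \int\zeta^Q\cJ\rho_\eps^{-Q}\ell_\eps^{\beta-Q}\le C\int L\abs{\nabla\zeta}^Q\ell_\eps^\beta+C\int\zeta^Q\,\frac\Sigma K ,
\]
where $C$ depends on $\beta_0$ but not on $\beta$, $\eps$ or $\zeta$.
\end{lemma}

\begin{proof}
On $B(y_0,R_0)$, let $t(y)=\max(d(y,y_0),\eps)$ and $\psi=t^{-Q}\log^{\beta-Q}(1/t)$. We claim that
\begin{equation}\label{eq:Ipsi}
 I\psi\le Ct^{1-Q}\log^{\beta+1-Q}(1/t).
\end{equation}
Fix $y$ and write $t=t(y)$. On $B(y,t/2)$ the function $\psi$ is comparable to $\psi(y)$, so this ball contributes at most $Ct\psi(y)$. The rest of $B(y_0,2t)$ contributes at most
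\[
 Ct^{1-Q}\int_{B(y_0,2t)}\psi\le Ct^{1-Q}\log^{\beta+1-Q}(1/t),
\]
because $\beta-Q\le\beta_0-Q<-1$. The remaining region, if it is not empty, contributes at most $C\int_{2t}^{R_0}r^{-Q}\log^{\beta-Q}(1/r)\,dr\le Ct\psi(y)$. This proves \eqref{eq:Ipsi}.

Let $E<\infty$ be the integral to be estimated. Note that $\rho^Q\psi(f)\le1$. Thus \eqref{eq:riesz}, \eqref{eq:L}, \eqref{eq:Ipsi} and H\"older's inequality give
\[
 E\le CE^{\frac{Q-1}Q}\Big(\int L\abs{\nabla\zeta}^Q\ell_\eps^\beta\Big)^{\frac1Q}+\int\zeta^Q\,\frac\Sigma K .
\]
Young's inequality finishes the proof.
\end{proof}

\section{Fibers and degrees}\label{sec:degree}

We first apply Lemma~\ref{lem:cacc} with $\beta=0$.

\begin{lemma}\label{lem:fiber}
Assume \eqref{eq:value} and \eqref{eq:L} on $M$, and let $f\not\equiv y_0$. Then $f^{-1}\{y_0\}$ is a null set and $\log\ell\in W^{1,s}_\loc(\Omega)$. If $p>Q-1$, then $f^{-1}\{y_0\}$ is totally disconnected.
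\end{lemma}

\begin{proof}
Since $\abs{\nabla\log\ell_\eps}^Q/K\le\cJ\rho_\eps^{-Q}\ell_\eps^{-Q}$, the gradients $\nabla\log\ell_\eps$ are bounded in $L^s_\loc(\Omega)$. Let $B\Subset\Omega$ be a small ball on which $f\not\equiv y_0$. The functions $\log\ell_\eps$ are uniformly bounded on an open subset of $B$, so they are bounded in $W^{1,s}(B)$ by (F2). Hence $\log\ell\in W^{1,s}(B)$, and the fiber is null in $B$. It follows that the interior of the fiber is closed in $M$, and therefore empty. This proves the first two claims.

Let $p>Q-1$, so that $s>Q-1$. At a point $x$ of the fiber, the averages of $\log\ell$ over $B(x,r)$ tend to infinity. If we had $\int_{B(x,r)}\abs{\nabla\log\ell}^s=O(r)$, then by (F2) consecutive dyadic averages would differ by $O(r^{1-(Q-1)/s})$, which is summable. Thus
\[
 \limsup_{r\to0}\frac1r\int_{B(x,r)}\abs{\nabla\log\ell}^s=\infty .
\]
By the $5r$-covering lemma, the set of such points has zero one-dimensional Hausdorff measure. It is therefore totally disconnected.
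\end{proof}

\begin{lemma}\label{lem:positive}
Assume \eqref{eq:value} with $K\in L^p_\loc$, $\Sigma/K\in L^q_\loc$ and $1/p+1/q<1$. If $U\Subset\Omega$ is open and $y_0\in f(U)\setminus f(\partial U)$, then $\deg(f,y_0,U)\ge1$.
\end{lemma}

\begin{proof}
We may take $p$ and $q$ finite. Suppose that the degree is at most zero. Choose $k_0$ with $\ell<k_0$ on $\partial U$, and put $U_k=U\cap\{\ell>k\}$. For $k_0\le k<l$, Corollary~\ref{cor:degree} gives
\[
 \int_{U\cap\{k<\ell<l\}}\rho^{-Q}J_f\le0 .
\]
The function $u=\min((\ell-k)_+,l-k)$ has compact support in $U$. By \eqref{eq:value},
\[
 \int_U\frac{\abs{\nabla u}^Q}K\le\int_{U_k}\frac\Sigma K\le C\mu(U_k)^{1-1/q}.
\]
The Sobolev conjugate of $s$ is $Qp$. Hence
\[
 \mu(U_l)\le C(l-k)^{-Qp}\mu(U_k)^{p(1-1/q)}.
\]
Since $p(1-1/q)>1$, Stampacchia's iteration gives $\mu(U_l)=0$ for some finite $l$. But $U_l$ is open and contains a point of the fiber, a contradiction.
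\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:value} and of Theorem~\ref{thm:main}\,\textup{(i)}]
We may take $p$ finite. Then \eqref{eq:L} holds with $L=K^{Q-1}$, so the closed set $Z=f^{-1}\{y_0\}$ is totally disconnected. Each $x_0\in Z$ therefore lies in a compact, relatively open set $Z_0\subset Z\cap\Omega$. Choose an open $U\Subset\Omega$ with $Z\cap\overline U=Z\cap U=Z_0$.

If $Z_0$ has at least $m$ points, then it splits into $m$ disjoint non-empty compact sets. Apply Lemma~\ref{lem:positive} to neighborhoods of these sets with disjoint closures in $U$. Additivity of the degree gives $m\le\deg(f,y_0,U)$. Thus $Z_0$ is finite, and $Z$ is discrete. Lemma~\ref{lem:positive} now gives $i(x_0,f)\ge1$. A non-zero index implies that the image of each neighborhood of $x_0$ is a neighborhood of $y_0$.

Case (i) of Theorem~\ref{thm:main} follows by taking $\Sigma=0$ and letting $y_0$ vary.
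\end{proof}

\section{Exponents below \texorpdfstring{$Q-1$}{Q-1}}\label{sec:low}

Let $f$ be as in case (ii) or (iii) of Theorem~\ref{thm:main}. Then $Q\ge4$, $\Sigma=0$ and $\cJ=J_f$. Lemma~\ref{lem:fiber} no longer rules out a continuum in the fiber. Instead, we estimate $r^{-Q}\int_{\{\rho<r\}}J_f$ from above, and show that every point of the fiber contributes a fixed amount to it.

\subsection{The inner distortion}

\begin{lemma}\label{lem:inner}
Locally, $\abs{Df^\#}^Q\le CK^\gamma J_f^{Q-1}$ a.e., where $\gamma=Q/2-1$ in case \textup{(ii)} and $\gamma=1$ in case \textup{(iii)}.
\end{lemma}

\begin{proof}
Where $J_f=0$, we have $Df=0$ and $Df^\#=0$. Elsewhere the Pansu differential is an isomorphism, with blocks $A_1=Df,A_2,\dots$ on the layers. The claim is invariant under composition with a dilation, so let $\abs{A_1}=1$. Then all blocks are bounded and $J_f\ge1/K$. Let $\sigma=\abs{A_1v}$, $\abs v=1$, be the least singular value of $A_1$. Since $\abs{Df^\#}=J_f/\sigma$, we have to show that $J_f\sigma^{-Q}\le CK^\gamma$.

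In case (ii), compactness gives a horizontal unit vector $v'$ with $\abs{[v,v']}\ge c$. As $\abs{A_2[v,v']}=\abs{[A_1v,A_1v']}\le C\sigma$, both $A_1$ and $A_2$ have a singular value at most $C\sigma$. Hence $J_f\le C\sigma^2$, and $J_f\sigma^{-Q}\le CJ_f^{1-Q/2}\le CK^{Q/2-1}$.

In case (iii), let $\omega_\xi$ and $\omega'_\xi$ be the matrices of $\xi([\cdot,\cdot])$ on $M$ and on $N$. By fatness, all their singular values are comparable to $\abs\xi$. The homomorphism property says that
\[
 A_1^T\omega_\xi'A_1=\omega_{A_2^T\xi}.
\]
Let $k$ be the rank of $H$, and put $\lambda=\abs{\det A_1}^{2/k}$. Taking determinants gives $\abs{A_2^T\xi}\approx\lambda\abs\xi$. Thus $J_f\approx\lambda^{k/2+n-k}=\lambda^{Q/2}$. Applying the same identity to $v$, with $\abs\xi=1$, gives $\lambda\le C\sigma$. Therefore $J_f\sigma^{-Q}\le C/J_f\le CK$.
\end{proof}

In both cases, the assumption on $p$ reads $p>(1+\gamma)(Q-1)/Q$. We may decrease $p$ so that also $p<Q-1$, and hence $s<Q-1$. Put $L=K^\gamma$ and $q=p/\gamma$. Then $q>1$, $1\le L\in L^q_\loc$, and \eqref{eq:L} holds. Moreover $1/p+1/q<Q/(Q-1)$, which is the condition on the exponents in \cite{BS2}. With $q'=q/(q-1)$, it is equivalent to
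\begin{equation}\label{eq:chi}
 \chi:=\frac{s_*}{Qq'}>1,\qquad\text{where }s_*=\frac{s(Q-1)}{Q-1-s}.
\end{equation}

\subsection{The choice of cutoffs}
Fix a small ball $B(x_1,2R)\Subset\Omega$ and write $B_a=B(x_1,a)$. Constants may now depend on this ball, on $K$ and on the exponents.

The number $s_*$ is the Sobolev exponent in dimension $Q-1$. In \cite{BS1,BS2} it comes from the Sobolev inequality on Euclidean spheres. We obtain it from Hedberg's argument \cite{He}, which needs no regularity of the spheres.

\begin{lemma}\label{lem:cutoff}
There are $C,m>0$ with the following property. Let $R/2\le a<b\le R$ and $0\le u\in W^{1,s}(B_b)$. Then there is a cutoff $\zeta$, supported in $B_b$ and equal to $1$ on $B_a$, such that
\[
 \norm{L^{1/Q}\abs{\nabla\zeta}u^\chi}_Q\le C(b-a)^{-m}\norm u_{W^{1,s}(B_b)}^\chi .
\]
\end{lemma}

\begin{proof}
Let $\norm u_{W^{1,s}(B_b)}=1$, $\kappa=b-a$ and $c=(a+b)/2$. Multiply $u$ by a radial cutoff in $B_b$ that equals $1$ on $B_c$, and let $g$ be the length of the gradient of the product. Then $\norm g_s\le C/\kappa$, and $u\le CIg$ a.e.\ on $B_c$.

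Push $g^s\mu$ forward to $\R$ by $d(x_1,\cdot)$ and apply the weak type inequality for the maximal function on $\R$. This gives a compact set $T\subset(a,c)$ with $\abs T\ge\kappa/4$ such that, for every $x$ in $S=\{x:d(x_1,x)\in T\}$ and every $r$,
\[
 \int_{B(x,r)}g^s\le C\kappa^{-1-s}r .
\]
For $x\in S$, summing over dyadic $r$ gives
\[
 Ig(x)\le C\sum_r\min\big(r\cM g(x),\ \kappa^{-1-\frac1s}r^{1-\frac{Q-1}s}\big)
 \le C\kappa^{-\frac{s+1}{Q-1}}\cM g(x)^{s/s_*}.
\]
Since $\cM$ is bounded on $L^s$, we get $\int_Su^{s_*}\le C\kappa^{-m'}$ for some $m'$. Now set $\zeta(x)=\abs{T\cap(d(x_1,x),\infty)}/\abs T$. Then $\abs{\nabla\zeta}\le4\kappa^{-1}1_S$, and by \eqref{eq:chi},
\[
 \int L\abs{\nabla\zeta}^Qu^{\chi Q}\le C\kappa^{-Q}\norm L_{L^q(B_R)}\Big(\int_Su^{s_*}\Big)^{1/q'}.\qedhere
\]
\end{proof}

We use this lemma together with a simple observation. Suppose that $u\ge0$ satisfies
\begin{equation}\label{eq:C}
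 \int\zeta^Q\frac{\abs{\nabla u}^Q}K\le C\int L\abs{\nabla\zeta}^Qu^Q
\end{equation}
for all cutoffs $\zeta$ in $B_{2R}$. Since $1/K\le L$, the H\"older and Sobolev inequalities applied to $\zeta u$ give
\begin{equation}\label{eq:C2}
 \norm u_{W^{1,s}(B_a)}\le C\norm{L^{1/Q}\abs{\nabla\zeta}u}_Q\quad\text{whenever }\zeta=1\text{ on }B_a .
\end{equation}

\subsection{The upper bound}
We need the lemma of Bombieri and Giusti \cite{BG} in the following form; see \cite[Lemma 2.2.6]{SC}. Let $\alpha_0>0$ and $g\ge1$. Suppose that $\int_{B_R}\log g\le C$ and
\begin{equation}\label{eq:BG}
 \norm g_{L^{\alpha_0}(B_a)}\le\big(C(b-a)^{-m}\big)^{1/\alpha}\norm g_{L^\alpha(B_b)}<\infty
\end{equation}
for all $R/2\le a<b\le R$ and $0<\alpha\le\min(1,\alpha_0/2)$. Then $\norm g_{L^{\alpha_0}(B_{3R/4})}$ is bounded in terms of $C$, $m$, $\alpha_0$ and $B_R$ only.

\begin{lemma}\label{lem:power}
For every $0<\beta_0<Q-1$, we have $\ell^{\beta_0/Q}\in W^{1,s}_\loc(\Omega)$.
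\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cacc}, the functions $\ell_\eps^{\beta/Q}$ satisfy \eqref{eq:C}, uniformly in $\eps$ and in $0<\beta\le\beta_0$. Put
\[
 E(\beta,a)=\norm{\ell_\eps^{\beta/Q}}_{W^{1,s}(B_a)}^{Q/\beta}.
\]
We use \eqref{eq:C2} first with the cutoff that Lemma~\ref{lem:cutoff} provides for $\ell_\eps^{\beta/(\chi Q)}$, and then with a standard cutoff. Taking $m\ge1$, we get
\begin{align}
 E(\beta,a)&\le\big(C(b-a)^{-m}\big)^{Q/\beta}E(\beta/\chi,b),\label{eq:M1}\\
 E(\beta,a)&\le\big(C(b-a)^{-m}\big)^{Q/\beta}\norm{\ell_\eps}_{L^{\beta q'}(B_b)}.\label{eq:M2}
\end{align}

Let $\alpha_0=\beta_0s/Q$, $0<\alpha\le\alpha_0$ and $\beta_j=\chi^{-j}\beta_0$. Let $k\ge1$ be the first index with $\beta_kq'\le\alpha$, so that $\beta_k\approx\alpha$. Apply \eqref{eq:M1} for $\beta_0,\dots,\beta_{k-1}$ and then \eqref{eq:M2} for $\beta_k$. In step $j$, increase the radius by $2^{j-k-1}(b-a)$. Since $1/\beta_j=\chi^{j-k}/\beta_k$, the product of the constants is at most $(C(b-a)^{-m'})^{1/\alpha}$ for some $m'$. H\"older's inequality then gives
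\begin{equation}\label{eq:M3}
 \norm{\ell_\eps}_{L^{\alpha_0}(B_a)}\le E(\beta_0,a)\le\big(C(b-a)^{-m'}\big)^{1/\alpha}\norm{\ell_\eps}_{L^\alpha(B_b)}.
\end{equation}
This is \eqref{eq:BG}, and $\log\ell_\eps$ is bounded in $L^1(B_R)$ by Lemma~\ref{lem:fiber}. Hence $\ell_\eps$ is bounded in $L^{\alpha_0}(B_{3R/4})$. By \eqref{eq:M3}, $E(\beta_0,R/2)$ is bounded as well. Let $\eps\to0$, and recall that $x_1\in\Omega$ was arbitrary.
\end{proof}

\begin{lemma}\label{lem:upper}
We have
\[
 \sup_{0<r<R_0}\ r^{-Q}\int_{B_{R/2}\cap\{\rho<r\}}J_f<\infty .
\]
\end{lemma}

\begin{proof}
Since $\chi>1$, we can choose $\beta\in(Q-1,Q)$ with $\beta/\chi<Q-1$. Lemmas~\ref{lem:power} and~\ref{lem:cutoff}, applied to $\ell^{\beta/(\chi Q)}$, give a cutoff $\zeta$ with $\zeta=1$ on $B_{R/2}$ and
\[
 E_1=\int L\abs{\nabla\zeta}^Q\ell^\beta<\infty .
\]
The number $\beta'=Q-\beta/(Q-1)$ lies in $(0,Q-1)$, and $\ell^{\beta'}\le\ell^\beta$. By Lemma~\ref{lem:cacc} and Fatou's lemma,
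\[
 E_2=\int\zeta^QJ_f\,\rho^{-Q}\ell^{-\beta/(Q-1)}<\infty .
\]
For $\psi=r^{-Q}1_{B(y_0,r)}$ we have $I\psi\le Cd(\cdot,y_0)^{1-Q}$, uniformly in $r$. Hence \eqref{eq:riesz}, \eqref{eq:L} and H\"older's inequality give
\[
 r^{-Q}\int_{\{\rho<r\}}\zeta^QJ_f\le C\int\zeta^{Q-1}\abs{\nabla\zeta}\abs{Df^\#}\rho^{1-Q}
 \le CE_1^{\frac1Q}E_2^{\frac{Q-1}Q}.\qedhere
\]
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lem:lower}
If $f(x_1)=y_0$, then for all sufficiently small $r$,
\[
 \int_{B_{2R}\cap\{\rho<r\}}J_f\ge\tfrac12\,\nu(B(y_0,r)).
\]
\end{lemma}

\begin{proof}
Suppose that the inequality fails for some small $r$. By Corollary~\ref{cor:area}, the set $f(B_{2R}\cap G)$ misses at least half of $B(y_0,r)$. Let $\zeta$ be any cutoff in $B_{2R}$. The density $P$ associated with $\eta=\zeta^Q$ vanishes a.e.\ outside $f(B_{2R}\cap G)$. Thus \eqref{eq:P2} applies to every radius $r'\in[r,2r]$, with a constant independent of $r$:
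\[
 \int_{\{\rho<r'\}}\zeta^QJ_f\le C\int\zeta^{Q-1}\abs{\nabla\zeta}\abs{Df^\#}(r'-\rho)_+ .
\]
By \eqref{eq:L} and H\"older's inequality, the left side is at most $C\int L\abs{\nabla\zeta}^Q(r'-\rho)_+^Q$. Consequently, the functions
\[
 u_j=(1+2^{-j}-\rho/r)_+,\qquad j\ge0,
\]
satisfy \eqref{eq:C} with a constant independent of $j$ and $r$.

Let $e_j$ be the $W^{1,s}$-norm of $u_j$ on $B_{(1+2^{-j})R/2}$. Where $u_{j+1}>0$ we have $u_j\ge2^{-j-1}$, so $u_{j+1}\le2^{(j+1)(\chi-1)}u_j^\chi$. Apply \eqref{eq:C2} to $u_{j+1}$, with the cutoff that Lemma~\ref{lem:cutoff} provides for $u_j$. This gives
\[
 e_{j+1}\le C^{j+1}e_j^\chi ,
\]
with $C$ independent of $r$. Since $\chi>1$, it follows that $e_j\to0$ if $e_0$ is below a threshold independent of $r$. With a standard cutoff, \eqref{eq:C2} gives
\[
 e_0^Q\le C\int_{B_{2R}\cap\{\rho<2r\}}L .
\]
The right side tends to zero with $r$, because the fiber is a null set. So if $r$ is small enough, then $e_j\to0$, and $\rho\ge r$ on $B_{R/2}$. This contradicts $\rho(x_1)=0$.
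\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,\textup{(ii)} and \textup{(iii)}]
Let $x_0\in M$ and $y_0=f(x_0)$. By Lemma~\ref{lem:upper}, there are a ball $B$ centered at $x_0$ and a constant $C_0$ such that
\[
 \int_{B\cap\{\rho<r\}}J_f\le C_0\,\nu(B(y_0,r))
\]
for all small $r$. Suppose that $B$ contains $k$ distinct points of $f^{-1}\{y_0\}$. Surround them by disjoint small balls in $B$, and apply Lemma~\ref{lem:lower} to each ball with a common small $r$. Since $J_f\ge0$, we obtain $k\le2C_0$. Hence $f$ is discrete.

As $p>1$ and $\Sigma=0$, Lemma~\ref{lem:positive} shows that $i(x_0,f)\ge1$ for every $x_0$. Thus $f$ is sense-preserving and open.
\end{proof}

\end{document}
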